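# Strong Approximation of Arbitrary Order for Stochastic Allen–Cahn Equations Driven by White Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit fully discrete schemes of arbitrarily high strong order for the stochastic Allen–Cahn equation with additive space-time white noise on the torus $\mathbb T^d$, $d\le3$. The case $d=3$ is the dynamical $\Phi^4_3$ model. For any $K,\delta>0$, the scheme uses $O(N^{d+2+\delta})$ independent standard normal variables and as many operations with precomputed coefficients. It returns all Fourier modes $|k|\le N$ of the solution at all grid times, with error $O(N^{-K})$ in every $L^p(\Omega)$. For $d=1$ it returns the values at all grid points with the same accuracy. The normal variables are adapted nonlinear functionals of the driving noise. Linear functionals do not suffice: for $d=3$, methods based on $n$ prescribed linear functionals have order at most $1/5$ in $n$, in every negative Sobolev norm.

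## 1. Introduction

Fully discrete schemes for parabolic stochastic partial differential equations (SPDEs) with space-time white noise converge slowly. In one dimension, with $M$ time steps and $N$ spatial points, the classical strong error is $M^{-1/4}+N^{-1/2}$ [13], and no method using the same noise increments does better [7]. The question of how far this order barrier can be raised by drawing other random variables goes back to [7, 18].

We study this question for the stochastic Allen–Cahn equation
$$
\partial_tu=\Delta u+bu-u^3+\xi\quad\text{on }(0,T]\times\mathbb T^d,\qquad u(0)=u_0\in C^\infty(\mathbb T^d).\tag{1.1}
$$
Here $b\in\mathbb R$, $d\in\{1,2,3\}$, and $\xi$ is space-time white noise. For $d\ge2$ the cube is renormalized as recalled in Section 2.1.

For $d=1$, Liu and Qiao [22] proved the orders $1/4$ in time and almost $1/2$ in space for a backward Euler–Galerkin scheme, allowing general monotone drifts with Dirichlet conditions. Gerencsér and Singh [12] doubled these orders in a negative Besov norm. Djurdjevac, Gerencsér and Kremp [8] reached temporal order almost $1$ by sampling the stochastic convolution. The best estimate we know of is that of Anzeletti, Gerencsér and Kremp [1],
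$$
O\big(M^{-1+\kappa}+N^{-3/2+\kappa}\big),\qquad\kappa>0.\tag{1.2}
$$
For $d=2$, a spatial order below $2/9$ was obtained in [23]. For $d=3$, lattice approximations were shown to converge in [16, 28], without an explicit rate. Sharp rates for regularizations of the KPZ equation are studied in [11]. All these approximations use linear functionals of the noise. The Taylor expansions of [19] have arbitrary order, but they involve iterated stochastic integrals for which no efficient sampling method is known.

Our approach has three steps. First, we eliminate the scales below $1/N$. The resulting effective force is a local polynomial of the noise, up to any power of $1/N$. Second, we find a measure-preserving change of the noise after which the resolved part of this force depends only on the resolved Gaussian variables, again up to any power of $1/N$. Third, we show that the scheme then solves (1.1) with a small additional force. To control the effect of that force, we prove that the solution map is globally Lipschitz, with a random constant having all moments. This replaces the monotonicity used in [22], which renormalization destroys.

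Our main result, Theorem 3.1, gives for all $K,\delta>0$ an explicit scheme of cost $O(N^{d+2+\delta})$ such that
$$
\Big\|\max_{0\le m\le M}\|P_Nu(t_m)-U^m\|_{L^\infty(\mathbb T^d)}\Big\|_{L^p(\Omega)}=O(N^{-K}),\qquad p<\infty.\tag{1.3}
$$
Here $P_N$ projects onto the frequencies $|k|\le N$, and $M\ge N^2$. For $d=1$ the same bound holds for the values of $u$ itself at all grid points. Thus every order is attained at almost the cost of the simplest scheme with $N^2$ steps. The inputs are exactly independent standard normal variables, defined on the probability space of $\xi$. In contrast, Theorem 4.1 shows that for $d=3$ no method using $N^5$ prescribed linear functionals has order above $1$ in $N$.

Several ideas come from earlier work.

- Raising the order by changing the driving noise is due, for finite-dimensional SDEs, to Cruzeiro, Malliavin and Thalmaier [4] and to Davie [6]. Davie's couplings of polynomial perturbations of normal laws are the closest precedent. Here we need a coupling that is local, causal and uniform in the dimension.
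- Correcting a discretization by local terms, order by order, is Symanzik's improvement program [26].
- The effective force is built by Kupiainen's renormalization group [21]; see also [9].
- The stability proof follows the restarting strategy of [20, 10]. It uses a multiplicative transformation in the spirit of [17], and scaling arguments related to [24, 3].

The result has limitations. The cost does not include the precomputation of the coefficients, which depend on $N$ but not on $u_0$ or the sample. The change of noise depends on $N$ and $u_0$, so the scheme generates samples of the solution but does not follow a noise path supplied in advance. We treat only the periodic cubic equation and report no numerical experiments.

Section 2 constructs the effective force and proves stability. Section 3 defines and analyzes the scheme. Section 4 proves the lower bound.

## 2. Preliminaries

### 2.1. Notations

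We take $T\in\mathbb N$, put $D=[0,T]\times\mathbb R^d$, and regard functions on $\mathbb T^d$ as periodic functions. For $z=(t,x)$ let $\|z\|=|t|^{1/2}+|x|$. Balls refer to this metric. The scales $\varepsilon\le\nu\le\mu$ are negative powers of two.

We write $\|\cdot\|_p$ for the $L^p(\Omega)$-norm with $p<\infty$, $\|\cdot\|_\infty$ for the supremum norm, and $\mathcal C^s$ for the Hölder–Besov spaces. The number $\kappa>0$ is arbitrarily small. Constants in $\lesssim$ never depend on the scales. A statement holds *with overwhelming probability* (w.o.p.) if, for every $A$, it fails with probability at most $C_A\mu^A$, uniformly in $\varepsilon$. We set
$$
\alpha_0=\tfrac12(d-2)_+,\qquad\alpha=\alpha_0+\tfrac1{100},\qquad\beta=3\alpha+\tfrac1{100}.
$$

Let $\mathcal L=\partial_t-\Delta$, and let $G$ be the heat kernel on $\mathbb R^d$, extended by zero to $t\le0$. Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ for $\|z\|\le1/2$ and to $0$ for $\|z\|\ge1$. Fix also a smooth $\vartheta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
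$$
G_\mu(t,x)=G(t,x)\chi(t/\mu^2,x/\mu),\qquad\Gamma_\mu=G_{2\mu}-G_\mu .
$$
We write $\langle F,\eta\rangle=\int_DF\eta$, integrating over one period if both factors are periodic, and $G\star F(z)=\langle F,G(z-\cdot)\rangle$. Define
$$
\|\phi\|_{\mu,r}=\max_{j+|k|\le r}\mu^{2j+|k|}\|\partial_t^j\partial_x^k\phi\|_{L^\infty(D)},\qquad\|\phi\|_\mu=\|\phi\|_{\mu,6}.
$$
Let $B_\mu$ be the set of complex periodic $\phi\in C^6(D)$ with $\|\phi\|_\mu<\mu^{-\alpha}$. Let $[F]_\mu$ be the supremum of $|\langle F,\eta\rangle|$ over all $\eta$ supported in a ball of radius $\mu$ with $\|\eta\|_\mu\le\mu^{-d-2}$. Then
$$
[F]_{2\mu}\le C_0[F]_\mu,\qquad\|\Gamma_\mu\star F\|_\mu\lesssim\mu^2[F]_\mu,\qquad\|(G-G_\mu)\star F\|_\mu\lesssim\min\big([F]_\mu,\|G\star F\|_\infty\big).\tag{2.1}
$$
The bounds by $[F]_\mu$ follow from a partition of unity at scale $\mu$. The bound by $\|G\star F\|_\infty$ holds because $G-G_\mu=G*\mathcal L(G-G_\mu)$, and $\mathcal L(G-G_\mu)$ is a smooth bump of scale $\mu$ supported in $t\ge0$. It therefore holds on every time interval $[0,t]$.

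Let $\varrho_\varepsilon$ be a standard compactly supported even mollifier in space. Put $\xi_\varepsilon=\varrho_\varepsilon*\xi$, $k_\mu=\varrho_\varepsilon*G_\mu$, and
$$
\bar\Sigma(z)=\int k_1(z-w)k_1(-w)\,dw,\qquad c_1=\mathbf 1_{d\ge2}\,\bar\Sigma(0),\qquad c_2=\mathbf 1_{d=3}\int G_1\bar\Sigma^2 .
$$
Then $c_1\lesssim\varepsilon^{-2\alpha_0-\kappa}$ and $c_2\lesssim\varepsilon^{-\kappa}$. Let
$$
f_\lambda(u)=-\lambda u^3+\lambda(b+3c_1)u-18\lambda^2c_2u,\qquad f=f_1,
$$
and consider
$$
\mathcal Lu=f(u)+\xi_\varepsilon+g.\tag{2.2}
$$
Denote by $u_\varepsilon$ the solution with $g=0$ and initial value $u_0$. It is known that $u_\varepsilon$ converges in probability in $C([0,T];\mathcal C^{-3/5})$ as $\varepsilon\to0$, and uniformly if $d=1$. The limit $u$ is the solution of (1.1). See [5, 15, 2, 25], and [10, Theorem 2.2] for mollification in space. Other conventions for $c_1,c_2$ only shift $b$.

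Put $X=G\star\xi_\varepsilon$ and $X_\mu=G_\mu\star\xi_\varepsilon$. By standard Gaussian estimates, the variables
$$
\sup_t\|X(t)\|_{\mathcal C^{-3/5}},\qquad\mu^{\alpha_0+\kappa}\|X-X_\mu\|_\mu,\qquad\varepsilon^{\alpha_0+\kappa}\|G_\varepsilon\star\xi_\varepsilon\|_\infty,\qquad\mu^{5/2+\kappa}[\xi_\varepsilon]_\mu\tag{2.3}
$$
have all moments bounded uniformly in the scales. For $d=1$, so does $\|X_\mu\|_\infty$.

### 2.2. Estimation of the Perturbation Series

The effective force at scale $\mu$, in a background field $\phi$, is the solution $F$ of
$$
F=f_\lambda(X_\mu+\phi+G_\mu\star F).\tag{2.4}
$$
Iteration gives a formal solution $\sum_{i\ge1}\lambda^iF^i_\mu(\phi)$, where
$$
F^i_\mu(\phi)=\sum_{q\le2i+1}F^{i,q}_\mu(\phi,\dots,\phi)
$$
and $F^{i,q}_\mu$ is $q$-linear. These maps are polynomials in the noise of degree at most $2i+1$. They are local and causal: their value at $z$ depends only on the noise and the arguments within distance $C_i\mu$ of $z$, at times not later than that of $z$.

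We need a version of Weinberg's power counting [27].

**Lemma 2.1.** *Let $\pi_v$ be finitely many measures supported in one ball of radius $\mu$. Suppose that $\pi_v$ gives mass at most $\sigma^{n_v}$ to every ball of radius $\sigma$, where $n_v>0$. Let $a_{vw}\ge0$, and assume that*
$$
\deg S:=\sum_{v\in S}n_v-\min_{v\in S}n_v-\sum_{\{v,w\}\subset S}a_{vw}>0\qquad\text{whenever }|S|\ge2 .
$$
*Then*
$$
\int\prod_{\{v,w\}}\|z_v-z_w\|^{-a_{vw}}\prod_v\pi_v(dz_v)\lesssim\mu^{\sum n_v-\sum a_{vw}}.
$$

*Proof.* By scaling take $\mu=1/2$. Let $\mathcal P_j$, $j\ge0$, be the partition into connected components for the relation $\|z_v-z_w\|\le2^{-j}$. Fix the sequence $(\mathcal P_j)$, and order the indices by increasing $n_v$.

For each $v$ but the first, let $j_v$ be the last $j$ at which $v$ is not first in its block. Then $z_v$ lies within $C2^{-j_v}$ of a specified earlier point. Also, $\|z_v-z_w\|>2^{-j}$ as soon as $\mathcal P_j$ separates $v$ and $w$. Integrating in reverse order bounds the contribution of the sequence by
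$$
C\prod_{j\ge1}\ \prod_{S\in\mathcal P_j,\,|S|\ge2}2^{-\deg S}\le C2^{-cJ},
$$
where $J$ is the last index with a block that is not a singleton. The number of sequences with given $J$ is polynomial in $J$, so the sum converges. ∎

**Lemma 2.2.** *Fix $i$ and let $\mu$ be small. Let $\eta$ be measurable and supported in a ball of radius $2\mu$, and suppose that*
$$
|\eta|\le\mu^{-d-2},\qquad|\phi_j|\le\mu^{-\alpha_0},\qquad|\phi_j(z)-\phi_j(z')|\le\mu^{-\alpha_0-1}\|z-z'\|.
$$
*Then $A_\varepsilon=\langle F^{i,q}_\mu(\phi_1,\dots,\phi_q),\eta\rangle$ converges in every $L^p(\Omega)$ as $\varepsilon\to0$, and*
$$
\|A_\varepsilon\|_p\lesssim\mu^{2(i-1)-(2i+1)\alpha_0-\kappa}.\tag{2.5}
$$
*For $d=1$ the pointwise bound on $\eta$ may be replaced by $\|\eta\|_{L^1}\le1$. For $d=3$ we have moreover*
$$
\|A_\varepsilon-A_{\varepsilon/2}\|_p\lesssim\varepsilon^{1-\kappa}\mu^{i-7/2}.\tag{2.6}
$$

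*Proof.* By hypercontractivity we may take $p=2$. Since $\|G_\mu\|_{L^1}\lesssim\mu^2$, supremum bounds prove the lemma for $d=1$. They also prove (2.5) when $\varepsilon=\mu$. For $d=3$ it therefore suffices to prove (2.6) and sum over dyadic $\varepsilon$.

*Step 1: diagrams.* The cubic term generates rooted trees in which each vertex has three slots. A slot holds a factor $X_\mu$, a factor $\phi_j$, or an *edge* $G_\mu$ to a child. The root is integrated against $\eta$. All vertices lie in a ball of radius $C\mu$, so periodicity plays no role.

By Wick's formula, some factors $X_\mu$ are joined by *pairings* $\Sigma(z,y)=\mathbb E[X_\mu(z)X_\mu(y)]$, and the others form a Wick product. A *loop* is a pairing within one vertex, and it can be placed in $3$ ways. A *sunset* is a parent and a child joined by two pairings, and it can be placed in $3\cdot3\cdot2=18$ ways. Each uses two slots of each of its vertices for pairings, so no vertex belongs to two of them.

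The linear terms of $f_\lambda$ therefore have exactly the following effect. Every loop becomes $\Sigma(z,z)-c_1-b/3$. Every sunset with parent $z$ and child $y$ becomes
$$
\mathsf S(z,y)\,dy-c_2\delta_z(dy),\qquad\mathsf S(z,y)=G_\mu(z-y)\Sigma(z,y)^2 .
$$
The second moment of a diagram is obtained from two copies of it by pairing their Wick products.

For $d=2$, pairings are $O(\|z-y\|^{-\kappa})$ and loops are $O((\sqrt t\wedge\mu)^{-\kappa})$. We put the loops into the measures $\pi_v$. Since the edges form a forest, $\deg S\ge2(|S|-1)-C\kappa>0$. Lemma 2.1 gives (2.5). Dominated convergence, applied to $\mathbb E[A_\varepsilon\bar A_{\varepsilon'}]$, gives the limit. From now on $d=3$.

*Step 2: bounds on the factors.* Let $\mathsf D$ denote the difference between the values for $\varepsilon$ and $\varepsilon/2$. By telescoping, $\mathsf DA$ is a sum of diagrams in which $\mathsf D$ falls on one loop, sunset, other pairing, or factor of the Wick product. We call this factor *marked*. Put
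$$
\|z\|_\varepsilon=\|z\|+\varepsilon,\qquad\omega(z)=(\sqrt t+\varepsilon)^{-1}+\mu^{-1}.
$$
The usual heat kernel estimates give
$$
|k_\mu(z)|\lesssim\|z\|_\varepsilon^{-3},\qquad|\mathsf Dk_\mu(z)|\lesssim\varepsilon\|z\|_\varepsilon^{-4},\qquad|k_\mu(z)-k_\mu(z')|\lesssim\|z-z'\|_\varepsilon\big(\|z\|_\varepsilon^{-4}+\|z'\|_\varepsilon^{-4}\big).\tag{2.7}
$$
The last bound also holds for $G_\mu$, with $\varepsilon=0$. By convolution, a pairing with $j\le2$ marks is $O(\varepsilon^j\|z-y\|_\varepsilon^{-1-j})$.

For $\|z-y\|\le\mu$, write $R(z,y)=\Sigma(z,y)-\bar\Sigma(z-y)$ as an integral over the noise variable $w$. The integrand vanishes unless $\max(\|z-w\|_\varepsilon,\|y-w\|_\varepsilon)\gtrsim1/\omega(z)$. Hence
$$
|R|\lesssim\omega(z),\qquad|\mathsf DR|\lesssim\varepsilon\,\omega(z)^2 .
$$
In particular, a loop is $O(\omega)$ and a marked loop is $O(\varepsilon\omega^2)$.

*Step 3: removing marks from sunsets.* We split each unmarked sunset into its two terms. Since $c_2\lesssim\varepsilon^{-\kappa}\mu\omega$, the second term can be bounded as a single vertex with a loop, times $\varepsilon^{-\kappa}\mu$.

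In a marked sunset, let $\Lambda(y)$ be the factor in the free slot of the child. The sunset contributes
$$
\int_D\mathsf D\mathsf S(z,y)\big(\Lambda(y)-\Lambda(z)\big)\,dy+\mathsf r(z)\Lambda(z),
$$
where
$$
\mathsf r(z)=\int_DG_\mu\,\mathsf D\big(R(\Sigma+\bar\Sigma)\big)\,dy+\int(\mathbf 1_D(y)G_\mu-G_1)\,\mathsf D(\bar\Sigma^2)\,dy .
$$
The last integrand vanishes unless $\|z-y\|_\varepsilon\gtrsim1/\omega(z)$. Step 2 thus gives
$$
|\mathsf r|\lesssim\varepsilon\mu\omega^2+\varepsilon^{1-\kappa}\omega\lesssim\varepsilon^{1-\kappa}\mu\omega^2 .
$$
So $\mathsf r$ acts as a marked loop times $\varepsilon^{-\kappa}\mu$.

In the other term, $\varepsilon^{-1}\|z-y\|_\varepsilon|\mathsf D\mathsf S|$ obeys the bound for an unmarked $\mathsf S$. By (2.7), the remaining factor $\varepsilon(\Lambda(y)-\Lambda(z))/\|z-y\|_\varepsilon$ is bounded as a marked $\Lambda$ attached to $y$ plus a marked $\Lambda$ attached to $z$. Here a marked edge means $\varepsilon\|\cdot\|^{-4}$ and a marked $\phi_j$ means $\varepsilon\mu^{-3/2}$. For a factor of the Wick product, the statement refers to its kernel.

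Now each diagram has one mark, and no sunset is marked. Moving $\Lambda$ to $z$ creates no new sunset, because $z$ receives only one new line.

*Step 4: power counting.* Take two copies of a diagram. Let a set $S$ of $k\ge2$ vertices contain $e$ edges and $c$ pairings, loops included, which carry $j\le2$ marks. Counting slots gives $2c+e\le3k$. This survives the move of $\Lambda$: if $S$ contains $z$ but not $y$, the three original slots of $z$ are not used inside $S$.

Let $a_v\in\{0,1,2\}$ be the exponent of $\omega$ at $v$, and put $n_v=5-a_v$. Then
$$
\deg S=5(k-1)-3e-c-j+\max_{v\in S}a_v .
$$
If $e\le k-2$, then $3e+c\le4k-5$, so $\deg S\ge k-j\ge0$. If $e=k-1$, then $S$ lies in one copy, so $j\le1$, and $c\le k$. This gives $\deg S\ge k-2-j+\max a_v$. A negative degree would require $k=c=2$, $j=1$ and no loop. That is a marked sunset, which we have excluded. Hence all degrees are nonnegative.

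Edges alone contribute at most $4e<5(k-1)$. So if $\deg S=0$, then $S$ contains two loops or a pairing between distinct vertices. We lower the exponents of all loops and pairings by $\kappa$, using
$$
\|z\|_\varepsilon^{-a}\le\varepsilon^{-\kappa}\|z\|^{\kappa-a},\qquad\omega^a\lesssim\varepsilon^{-\kappa}(\sqrt t\wedge\mu)^{\kappa-a}.
$$
All degrees become positive, and the loop weights become locally integrable. Lemma 2.1 now applies.

For a diagram with $i$ vertices, the two copies contribute $\mu^{10i}$ from the vertices, $\mu^{-10}$ from $\eta$, $\mu^{-6(i-1)}$ from the edges, $\mu^{-(2i+1)}$ from the other slots, and $(\varepsilon/\mu)^2$ from the marks. The second moment is therefore $O(\varepsilon^{2-C\kappa}\mu^{2i-7})$. Each vertex removed in Step 3 is compensated by the factor $\mu$ obtained there. This proves (2.6). ∎

These bounds become uniform in the smooth arguments as follows. Cover one period of $D$ by $O(\mu^{-d-2})$ boxes of scale $\mu$. In each box, extend $\phi$ and $\eta$ by reflection if necessary, cut them off, and expand them in Fourier series. The normalized coefficients are $O((1+|k|)^{-6})$, while the rescaled Lipschitz constant of the $k$-th mode is $O(1+|k|)$. Since $\sum_{k\in\mathbb Z^{d+1}}(1+|k|)^{-5}<\infty$, Lemma 2.2 with large $p$ gives
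$$
\Big\|\sup_{\phi\in B_\mu}[F^i_\mu(\phi)]_\mu\Big\|_p\lesssim\mu^{2(i-1)-(2i+1)\alpha-\kappa}.\tag{2.8}
$$

### 2.3. The Effective Force

**Lemma 2.3.** *W.o.p., Eq. (2.4) has a continuous solution $F=F_\mu(\lambda,\phi)$ for all $|\lambda|<\mu^{-1/2}$ and $\phi\in B_\mu$. It is holomorphic in $(\lambda,\phi)$, is real for real arguments, and has Taylor coefficients $F^i_\mu(\phi)$ in $\lambda$. Moreover,*
$$
\mu^2[F]_\mu+\|G_\mu\star F\|_\infty\lesssim|\lambda|\mu^{2-\beta}.\tag{2.9}
$$

*Proof.* Choose $i_0$ with $3C_0\sum_{i>i_0}2^{-(i-1)/2}\le2^{-\beta}$. By (2.3) and (2.8), w.o.p. we have $\|G_\varepsilon\star\xi_\varepsilon\|_\infty\le\varepsilon^{-\alpha}$ and, for all $\nu\in[\varepsilon,\mu]$ and $i\le i_0$,
$$
\|X-X_\nu\|_\nu\le\nu^{-\alpha+1/200},\qquad\sup_{B_\nu}[F^i_\nu]_\nu\le\nu^{(2-2\alpha)(i-1)-\beta}.\tag{2.10}
$$
For small $\mu$, we construct $F_\nu$ by induction on $\nu$, together with the bound
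$$
[F_\nu(\lambda,\phi)]_\nu\le3|\lambda|\nu^{-\beta},\qquad|\lambda|<\nu^{-1/2},\quad\phi\in B_\nu.\tag{2.11}
$$

Let $\nu=\varepsilon$. For $|u|\le3\varepsilon^{-\alpha}$ we have $|f_\lambda|\lesssim|\lambda|\varepsilon^{-3\alpha}$ and $|f_\lambda'|\lesssim|\lambda|\varepsilon^{-2\alpha}$. Since $\|G_\varepsilon\|_{L^1}\lesssim\varepsilon^2$, a contraction in the supremum norm solves (2.4) and gives (2.9) and (2.11).

Given $F_\nu$, take $\phi\in B_{2\nu}\subset2^{-\alpha}B_\nu$ and $|\lambda|<\nu^{-1/2}$, and solve
$$
\zeta=X_{2\nu}-X_\nu+\Gamma_\nu\star F_\nu(\lambda,\phi+\zeta).\tag{2.12}
$$
On the ball $\|\zeta\|_\nu\le\frac12(1-2^{-\alpha})\nu^{-\alpha}$, the right side has norm $o(\nu^{-\alpha})$. By Cauchy's estimate, its Lipschitz constant is $O(|\lambda|\nu^{2-\beta+\alpha})=O(|\lambda|\nu^{0.97})$. So there is a fixed point, holomorphic in $(\lambda,\phi)$. Then $F_{2\nu}(\lambda,\phi):=F_\nu(\lambda,\phi+\zeta)$ solves (2.4) at scale $2\nu$, and its Taylor coefficients must be the $F^i_{2\nu}(\phi)$.

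We have $[F_{2\nu}]_{2\nu}\le3C_0|\lambda|\nu^{-\beta}$ on the disc $|\lambda|<\nu^{-1/2}$. On the smaller disc $|\lambda|<(2\nu)^{-1/2}$, Cauchy's estimate and the choice of $i_0$ bound the sum of the terms $i>i_0$ by $|\lambda|(2\nu)^{-\beta}$. By (2.10), the other terms sum to at most $2|\lambda|(2\nu)^{-\beta}$. This closes the induction.

Finally, write $G_\mu=G_\varepsilon+\sum_{\varepsilon\le\nu<\mu}\Gamma_\nu$ and use (2.1) and (2.11) at each scale. This bounds $G_\mu\star F$. ∎

Write $F_\mu(\phi)=F_\mu(1,\phi)$ and
$$
\Xi(\phi)=\xi_\varepsilon+F_\mu(\phi),\qquad\Xi^L(\phi)=\xi_\varepsilon+\sum_{i\le L}F^i_\mu(\phi).
$$
For $\phi,\phi'\in\frac12B_\mu$, Cauchy's estimates show that $E=\Xi^L(\phi')-\Xi(\phi)$ satisfies
$$
[E]_\mu+\|G_\mu\star E\|_\infty\lesssim\mu^{-2}\big(\mu^{L/2}+\|\phi-\phi'\|_\mu\big).\tag{2.13}
$$

Every real $\phi\in B_\mu$ yields an exact solution of a forced equation. Indeed, for any $\psi$ with $\mathcal L\psi=0$, put
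$$
\tilde u=\phi+G_\mu\star\Xi(\phi),\qquad e=\phi-\psi-(G-G_\mu)\star\Xi(\phi).\tag{2.14}
$$
Then $\Xi(\phi)=\xi_\varepsilon+f(\tilde u)$ and $\tilde u=\psi+e+G\star\Xi(\phi)$. So $\tilde u$ solves (2.2) with $g=\mathcal Le$ and initial value $\phi(0)$.

### 2.4. *A Priori* Estimation and Stability

**Lemma 2.4.** *There is a random variable $\mathcal K_\varepsilon$, with all moments bounded uniformly in $\varepsilon$, for which the following holds pathwise. If $u_1,u_2$ are continuous solutions of (2.2) on an interval $[0,t]\subset[0,T]$, with $C^1$ forces satisfying $|g_j|\le1$, then on this interval*
$$
\|u_1-u_2\|_\infty\le\mathcal K_\varepsilon\big(\|u_1(0)-u_2(0)\|_\infty+\|g_1-g_2\|_\infty\big).\tag{2.15}
$$
*Moreover, $\|u_\varepsilon-X\|_\infty\lesssim\mu^{-1}$ w.o.p. Consequently, $\|u-G\star\xi\|_\infty$ has all moments.*

*Proof. Step 1: a reference solution.* Let $u^a$ solve (2.2) with $g=0$ and constant initial value $a$. Put $\bar u=u^0$ and $J=\partial_au^a|_{a=0}$. We claim that w.o.p., for $t\le\mu^2$,
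$$
\|(\bar u-X)(t)\|_\infty\le1,\qquad\|\bar u(t)\|_{\mathcal C^{-3/5}}\le\mu^{-1/5},\qquad\|J(t)-1\|_{\mathcal C^{9/10}}\le\tfrac12 .\tag{2.16}
$$

The kernel $\tilde\Gamma=(G-G_\mu)\vartheta(t/\mu^2)$ obeys the same bound as $\Gamma_\mu$ in (2.1). As in (2.12), for $|a|\le1$ we can solve
$$
\phi_\mu=a+X-X_\mu+\tilde\Gamma\star F_\mu(\phi_\mu).
$$
On $[0,\mu^2]$ we then have $u^a=a+X+(G_\mu+\tilde\Gamma)\star F_\mu(\phi_\mu)$. The first two claims follow from (2.9) and (2.3).

Define $\phi_\nu=\phi_{2\nu}+\zeta_\nu$ by (2.12), and let a dot denote $\partial_a$ at $a=0$. The Lipschitz bounds above give
$$
\|\dot\phi_\mu-1\|_\mu\lesssim\mu^{0.97},\qquad\|\dot\zeta_\nu\|_\nu\lesssim\nu^{0.97}\|\dot\phi_\nu\|_\nu .
$$
Hence $\|\dot\phi_\nu\|_\nu\le2$ for all $\nu$, and $\|\dot\zeta_\nu(t)\|_{\mathcal C^{9/10}}\lesssim\nu^{0.07}$. Finally, $J=\dot\phi_\varepsilon+G_\varepsilon\star(f'(\bar u)J)$. The last term is $O(\varepsilon^{0.98})$ and its gradient is $O(\varepsilon^{-0.02})$. Summing over the scales proves the third claim.

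*Step 2: a deterministic estimate.* Assume (2.16) with $\mu$ small. For a solution $u_1$ with force $g$, put $w=(u_1-\bar u)/J$. Since $\mathcal LJ=f'(\bar u)J$, the renormalization constants cancel:
$$
\mathcal Lw=2\nabla\log J\cdot\nabla w-3\bar uJw^2-J^2w^3+g/J .
$$
For $t_0>0$ and $\sigma\lesssim\mu$, let $\hat w(s,x)=\sigma w(t_0+\sigma^2s,\sigma x)$. We consider those $s\le1$ for which the solution is given and (2.16) holds. Then
$$
\mathcal L\hat w=-a\hat w^3+B\cdot\nabla\hat w+A\hat w^2+\hat g,\qquad\tfrac14\le a\le\tfrac94,
$$
$$
\|B\|_{\mathcal C^{-1/10}}+\|A\|_{\mathcal C^{-3/5}}+\|\hat g\|_\infty\lesssim\sigma^{1/5}.
$$

Let $\|v\|_*=\sup_s\big(\|v(s)\|_\infty+s^{3/5}\|v(s)\|_{\mathcal C^{6/5}}\big)$. The heat semigroup estimates give
$$
\|G\star F\|_*\lesssim\sup_ss^{3/5}\|F(s)\|_{\mathcal C^{-3/5}}.
$$
In both products $B\cdot\nabla\hat w$ and $A\hat w^2$, the regularities have positive sum. Thus
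$$
\|\hat w\|_*\lesssim\|\hat w(0)\|_\infty+\|\hat w\|_*^3+\sigma^{1/5}(1+\|\hat w\|_*)^2 .
$$
By continuity in time, there is an absolute $\theta>0$ such that, for small $\mu$, the bound $\|\hat w(0)\|_\infty\le\theta$ implies $\|\hat w\|_*\lesssim\theta$.

In that case, the Duhamel integral of the last three terms of the equation is $O(\sigma^{1/5})$ in the supremum norm. Subtract it and apply the maximum principle to get
$$
\|\hat w(s)\|_\infty\le(\theta^{-2}+s/2)^{-1/2}+C\sigma^{1/5}.
$$
So for small $\mu$ we have $\|\hat w(s)\|_\infty\le2\theta$ and $\|\hat w(1)\|_\infty\le q\theta$, with an absolute $q<1$.

Given $t\le\mu^2$, start at $t_0=t/2$ with $\sigma_0\le\sqrt t$ so small that $\sigma_0\|w(t_0)\|_\infty\le\theta$. Iterate with $t_{j+1}=t_j+\sigma_j^2$ and $\sigma_{j+1}=\sigma_j/q$. The step containing $t$ has $\sigma_j\asymp\sqrt t$. Therefore
$$
\|w(t)\|_\infty\lesssim t^{-1/2},\tag{2.17}
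$$
whatever the initial value.

Now take two solutions, and let $\sigma=c\sqrt{t_0}$ with $c$ so small that $\|\hat w_j(0)\|_\infty\le\theta$. The difference $v=\hat w_1-\hat w_2$ solves
$$
\mathcal Lv=-Vv+B\cdot\nabla v+A(\hat w_1+\hat w_2)v+\hat g_1-\hat g_2,\qquad0\le V\lesssim\theta^2 .
$$
As before, $\|v\|_*\lesssim\|v(0)\|_\infty+\|\hat g_1-\hat g_2\|_\infty$. Subtract the Duhamel integral of all terms but $-Vv$, and use the maximum principle. For $t_0\le t\le(1+c^2)t_0$ this gives
$$
\|(w_1-w_2)(t)\|_\infty\le(1+Ct_0^{1/10})\|(w_1-w_2)(t_0)\|_\infty+Ct_0\|g_1-g_2\|_\infty .
$$
Along a geometric sequence of times tending to zero, these factors have a bounded product. Hence (2.15) holds on $[0,\mu^2]$ with an absolute constant $C_1\ge1$.

*Step 3: a random partition.* Consider the intervals $I=[k4^{-j},(k+1)4^{-j}]\subset[0,T]$. If $2^{-j}>\varepsilon$, call $I$ *good* when $\mu=2^{-j}$ is small enough for Step 2 and (2.16) holds for the objects restarted at the left end of $I$. If $2^{-j}\le\varepsilon$, always call $I$ good. There the bound of Step 2 follows directly from the maximum principle, since $f'\le C\varepsilon^{-2}$.

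Intervals with disjoint interiors are good independently, and $\mathbb P(I\text{ is bad})\le C_A2^{-Aj}$ for every $A$. Starting from the unit intervals, split bad intervals into four until all are good. If $n$ intervals are split, (2.15) holds with
$$
\mathcal K_\varepsilon=(T+3n)C_1^{T+3n}.
$$
The minimal split intervals are bad and have disjoint interiors. Every split interval contains one of them, so $n\le\sum(j(I)+1)$, summed over the minimal ones. Summing over all possible families of minimal intervals gives, for every $\Lambda\ge1$,
$$
\mathbb E\Lambda^n\le\prod_I\big(1+\Lambda^{j(I)+1}\,\mathbb P(I\text{ is bad})\big)\le\exp\Big(C_AT\sum_j4^j\Lambda^{j+1}2^{-Aj}\Big).
$$
This is finite for large $A$, which proves the moment bounds on $\mathcal K_\varepsilon$.

For the remaining claims, use the windows $[s,s+\mu^2]$ with $s\in\frac12\mu^2\mathbb N_0$. W.o.p. they all satisfy (2.16). On the second half of each window, (2.17) gives
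$$
\|(u_\varepsilon-X)(t)\|_\infty\lesssim\mu^{-1}+\|e^{(t-s)\Delta}X(s)\|_\infty,
$$
which is $O(\mu^{-1})$ w.o.p. by (2.3). On the first window, compare $u_\varepsilon$ with $\bar u$ by Step 2. Letting $\varepsilon\to0$ gives the last assertion. ∎

## 3. Fully Discrete Approximation

### 3.1. The Corrected Exponential Galerkin Scheme

Let $N=1/\mu$ be large. The scheme has three parameters, to be chosen in this order: an integer $L$, a number $\gamma\in(0,1/10)$, and an integer $r\ge6$. Take a dyadic $h$ with $\ell:=\mu/h\asymp N^\gamma$, and put $\tau=h^2$, $t_m=m\tau$ and $M=T/\tau$. The grid $\tau\mathbb Z\times h\mathbb Z^d$ divides space-time into cells. Those between $t_m$ and $t_{m+1}$ form *layer $m$*.

On each cell, the *resolved space* is spanned by the polynomials of degree less than $r$. If $d=1$, we add the restrictions of the $O(\ell^3)$ functions $G_\mu(z-\cdot)$, with $z$ a grid point, that do not vanish on the cell. Let $(e_a)$ be the union of orthonormal bases of these spaces, chosen to be translates of each other. Let $\Pi$ be the projection onto their span.

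Fix an interpolation operator $I\Phi=\sum_z\Phi(z)\theta_z$ on the grid that reproduces polynomials of degree less than $r$. The $\theta_z$ are translates of one smooth compactly supported function, rescaled to scale $h$. Such an operator is obtained by blending local Lagrange interpolants with a partition of unity. Finally, let
$$
\psi(t)=e^{t\Delta}P_Nu_0\quad(t\ge-\mu^2),\qquad H=(G-G_\mu)\big(1-\vartheta(t/(h\mu))\big).
$$
The kernel $H$ vanishes for $t\le h\mu=\ell\tau$. On the support of $G-G_\mu-H$ we have $|x|\gtrsim\mu$ and $|x|^2/t\gtrsim\ell$. So this difference and its derivatives are $O(\mu^A)$ for every $A$, with Gaussian decay in $x$.

Given independent standard normal variables $Z=(Z_a)$, the scheme is
$$
\begin{aligned}
&Y=\sum_aY_ae_a,\qquad Y_a=Z_a+Q_a(Z,y),\\
&\Phi=\psi+H\star Y,\qquad y_z=\max\big(-1,\min(1,\mu^\alpha\Phi(z))\big),\\
&U^{m+1}=e^{\tau\Delta}U^m+P_N\int_{t_m}^{t_{m+1}}e^{(t_{m+1}-s)\Delta}Y(s)\,ds,\qquad U^0=P_Nu_0 .
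\end{aligned}\tag{3.1}
$$
For $d=1$ it also returns $U(z)=\Phi(z)+G_\mu\star Y(z)$ at the grid points.

For $a$ in layer $m$, the polynomial $Q_a$ will involve only inputs from layers $\le m$, and values $y_z$ at times $\le t_{m+1}+C_r\tau$. Because $H$ has delay $\ell\tau$, these $y_z$ are determined by layers $<m$. The scheme is therefore explicit.

To construct $Q_a$, put $\phi_y=\mu^{-\alpha}\sum_zy_z\theta_z$ and
$$
\bar R_{a,i}=\mu^{-i/2}\lim_{\varepsilon\to0}\langle F^i_\mu(\phi_y),e_a\rangle,\qquad1\le i\le L .
$$
For a polynomial $R=\sum_ky^kR_k$ in $y$ with random coefficients, let $|\!|\!|R|\!|\!|=\sum_k\|R_k\|_2$. Expanding in the $\theta_z$ and using Lemma 2.2, we obtain
$$
|\!|\!|\bar R_{a,i}|\!|\!|\lesssim\ell^C\mu^{-i/2+(d+2)/2+2(i-1)-(2i+1)\alpha-\kappa}\le\ell^C .
$$
Here and below, the exponent in $\ell^C$ depends only on $L$. Multiplicative constants may also depend on $\gamma$ and $r$.

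Complete the resolved basis of each cell to an orthonormal basis of its $L^2$ space, in the same way in all cells. Keep finitely many of the new functions, and call them *hidden*. Let $w$ be the standard Gaussian vector of the resolved and hidden coordinates of $\xi$, so that $w_a=\langle\xi,e_a\rangle$. Let $R_{a,i}(w,y)$ be the conditional expectation of $\bar R_{a,i}$ given $w$. By martingale convergence, we can keep enough hidden functions that
$$
|\!|\!|R_{a,i}-\bar R_{a,i}|\!|\!|\le\mu^L.\tag{3.2}
$$
Distinct cells carry independent noise, so $R_{a,i}$ is still local and causal.

Call a polynomial in $(w,y)$ *admissible at $a$* if, with $C=C(L)$,

- its degree is at most $C$,
- its variables lie within distance $C\mu$ of the cell of $a$, and
- its norm $|\!|\!|\cdot|\!|\!|$ is $O(\ell^C)$.

The same definition applies to polynomial vector fields $v$ in $w$, using the Euclidean norm and requiring the nonzero components to lie in that neighborhood too. We identify $v$ with the operator $v\cdot\nabla_w$. We call $v$ *divergence free* if $w\cdot v-\operatorname{div}_wv=0$.

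Order the pairs $(m,i)$, $0\le m<M$, $1\le i\le L$, lexicographically.

**Lemma 3.1.** *There are polynomials $Q_{a,i}$ and divergence-free vector fields $v_{a,i}$, all admissible at $a$, with the following properties.*

1. *For $a$ in layer $m$, they involve only coordinates of $w$ in layers $\le m$, and values $y_z$ at times $\le t_{m+1}+C_r\tau$.*
2. *The polynomial $Q_{a,i}$ contains no hidden variable. The only resolved component of $v_{a,i}$ is the $a$-th.*
3. *Let $V_{m,i}$ be the sum of the $v_{a,i}$ over layer $m$. Applying the operators $\exp(\lambda^iV_{m,i})$ in increasing order transforms the formal series $w_a+\sum_i\lambda^iR_{a,i}$ into $w_a+\sum_i\lambda^iQ_{a,i}$, modulo $\lambda^{L+1}$.*

*The bounds do not depend on the number of hidden variables.*

*Proof.* Let $\mathbb E'$, $\nabla'$ and $\mathcal N=w'\cdot\nabla'-\Delta'$ be the expectation, gradient and number operator in the hidden variables $w'$. Suppose the fields preceding $(m,i)$ have been constructed. For $a$ in layer $m$, apply their exponentials to $w_a+\sum_j\lambda^jR_{a,j}$, and let $S_{a,i}$ be the resulting coefficient of $\lambda^i$. Define
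$$
Q_{a,i}=\mathbb E'S_{a,i},\qquad g=Q_{a,i}-S_{a,i},\qquad v_{a,i}=g\,\partial_a-\big(\nabla'\mathcal N^{-1}(w_ag-\partial_ag)\big)\cdot\nabla'.\tag{3.3}
$$
Since $\mathbb E'g=0$, we also have $\mathbb E'(w_ag-\partial_ag)=0$, so $\mathcal N^{-1}$ is defined on it. The two terms of $v_{a,i}$ have opposite Gaussian divergences. Properties 1 and 2 follow by induction.

The operator $\exp(\lambda^iV_{m,i})$ leaves the orders below $i$ unchanged. At order $i$ it adds $V_{m,i}w_a=g$, which turns $S_{a,i}$ into $Q_{a,i}$. The fields of later layers annihilate $w_a$ and all $Q_{a,j}$, by properties 1 and 2. This proves property 3.

We prove admissibility by induction on $i$, for all layers at once. Take Gaussian polynomials of bounded degree, possibly vector valued. On these, products, gradients, $\mathbb E'$ and $\mathcal N^{-1}$ are bounded in $L^2$ uniformly in the dimension, by the chaos expansion and hypercontractivity. They introduce no new variables.

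Now $S_{a,i}$ is a combination, with coefficients in $[0,1]$, of terms
$$
v_{a_1,i_1}\cdots v_{a_k,i_k}R_{a,j},\qquad j+i_1+\dots+i_k=i,\qquad R_{a,0}:=w_a .
$$
A field of index $i$ can occur only in a term $v_{a_1,i}w_a$ with $a_1$ in an earlier layer, and that term is zero. So only fields of smaller index matter. By the induction hypothesis, a term vanishes unless all the $a_l$ lie within $C\mu$ of $a$. There are $O(\ell^C)$ such terms. Hence $S_{a,i}$ is admissible, and by (3.3) so are $Q_{a,i}$ and $v_{a,i}$. ∎

We complete the definition of (3.1) by setting
$$
Q_a=\sum_{i\le L}\mu^{i/2}Q_{a,i}.
$$
The construction commutes with grid translations in space, and in time after an initial period of length $O(\mu^2)$. So all the $Q_a$ are described by one table of $O(\ell^C)$ coefficients, independent of $u_0$ and $T$. The hidden variables serve only to compute this table and are never sampled.

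### 3.2. Strong Convergence Rate

Given $L$ and $\delta\in(0,1)$, choose $\gamma$ so small that every power $\ell^C$ in this section is at most $N^{\delta/2}$. Then choose $r$ with $\ell^{-r}\le\mu^{L/2}$. We first construct the inputs from the driving noise.

**Lemma 3.2.** *There are independent standard normal variables $Z_a$, those of layer $m$ being measurable with respect to $\xi|_{[0,t_{m+1}]}$, such that the scheme (3.1) satisfies*
$$
\max_a\big\|Y_a-\langle\Xi^L(\phi_y),e_a\rangle\big\|_p\lesssim\mu^{L/2-3}\tag{3.4}
$$
*for all sufficiently small $\varepsilon$. The $Z_a$ do not depend on $\varepsilon$.*

*Proof.* A divergence-free polynomial field $v$ has a global flow from almost every point, and this flow preserves the Gaussian measure. Indeed, the local flow preserves it by Liouville's theorem. The expected length of a trajectory before time $s$ and before explosion is therefore at most $s\,\mathbb E|v|$, which excludes explosion.

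Put $\lambda=\mu^{1/2}$. Starting from $w$, follow the flows of the fields $-V_{m,i}$ for times $\lambda^i$, in increasing order of $(m,i)$. Once layer $m$ is finished, its resolved coordinates never move again. We call them $Z_a$.

The values $y_z$ needed in $V_{m,i}$ are computed by (3.1) from the $Z_a$ of layers $<m$. These coordinates are constant along the flow of $V_{m,i}$. Conditioning on them shows that this flow preserves the Gaussian measure. Thus the whole vector is standard Gaussian at every stage, and in particular so is $Z$. Measurability follows from property 1.

Let $w^{(n)}$ be the vector after $n$ flows. Let $S^{(n)}$ be the formal series for $a$ after $n$ exponentials, truncated at order $L$. Its coefficients are admissible, as in Lemma 3.1. We apply Taylor's formula along the $n$-th flow, pathwise, with $y$ fixed at its realized value. It shows that
$$
S^{(n-1)}(w^{(n-1)},y)-S^{(n)}(w^{(n)},y)
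$$
is $\lambda^{L+1}$ times a bounded combination of averages of admissible polynomials along this flow.

Since $|y_z|\le1$, each such polynomial $\sum_ky^kR_k$ is bounded by $\sum_k|R_k|$. Its argument is standard Gaussian, so the difference is $O(\ell^C\lambda^{L+1})$ in $L^p(\Omega)$. Summing over the $ML\lesssim\mu^{-3}$ flows and using property 3 gives
$$
\Big\|w_a+\sum_i\mu^{i/2}R_{a,i}(w,y)-Y_a\Big\|_p\lesssim\mu^{L/2-3}.
$$
Now use (3.2) and the convergence of the coefficients in Lemma 2.2. ∎

We can now prove the main result.

**Theorem 3.1.** *Let $d\in\{1,2,3\}$, $K>0$ and $\delta\in(0,1)$. There are $L,\gamma,r$, depending only on $K$ and $\delta$, such that the following holds for all large dyadic $N$.*

*With its coefficients and convolution weights precomputed, the scheme (3.1) uses $O(N^{d+2+\delta})$ standard normal variables and arithmetic operations. With the inputs of Lemma 3.2, for every $p<\infty$,*
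$$
\Big\|\max_{0\le m\le M}\|P_Nu(t_m)-U^m\|_\infty\Big\|_p\le CN^{-K},\tag{3.5}
$$
*where $C=C(K,\delta,p,T,b,u_0)$. If $d=1$, then also*
$$
\Big\|\max_{z\in D\cap(\tau\mathbb Z\times h\mathbb Z)}|u(z)-U(z)|\Big\|_p\le CN^{-K}.\tag{3.6}
$$

*Proof. Step 1: cost.* There are $O(N^{d+2}\ell^C)$ indices $a$, and each $Q_a$ has $O(\ell^C)$ monomials. For each type of basis function, the grid values of $H\star Y$ and $G_\mu\star Y$ are discrete convolutions that are causal in time. They can be computed as the scheme advances by fast Fourier transforms, at a logarithmic extra cost [14]. The update of $U^m$ takes one transform per layer and type. The total cost is $O(N^{d+2}\ell^C\log^2N)$, as claimed.

*Step 2: a good event.* The scheme and its inputs do not depend on the time horizon. We may therefore enlarge $T$ by one and prove the error bounds up to time $T-1$. Call a quantity *small* if it is $O(\mu^{L/2-c})$ with an absolute constant $c$. We take $L$ large.

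For all sufficiently small $\varepsilon$, the following hold w.o.p.

- The conclusions of Lemma 2.3 hold, together with (2.10), and $[\xi_\varepsilon]_\mu\le\mu^{-3}$.
- By Lemma 2.4, $\mathcal K_\varepsilon\le\mu^{-1}$ and $\|u_\varepsilon-X\|_\infty\le\mu^{-1/200}$.
- By admissibility, $\|Y\|_{L^2}\le\mu^{-4}$. By (3.4), $\|Y-\Pi\Xi^L(\phi_y)\|_{L^2}$ is small.
- For every cell $\mathsf c$, every $\phi\in B_\mu$ and every $\eta\in C^6(\mathsf c)$,
$$
\Big|\int_{\mathsf c}\Xi^L(\phi)\,\eta\Big|\le\|\eta\|_h,\tag{3.7}
$$
with the norm taken on $\mathsf c$.

The last bound is proved like (2.8), expanding $\eta$ at scale $h$. This is allowed because Lemma 2.2 requires only that the test function be bounded.

On this event $\|\Phi\|_{\mu,r}\lesssim\mu^{-7}$. Hence $\|I\Phi-\Phi\|_\mu\lesssim\ell^{12-r}\mu^{-7}$ is small.

*Step 3: consistency.* Suppose that $\phi_y$ agrees on $[0,t_m]$ with some $\phi'\in B_\mu$. Let $\eta$ be periodic, with $\|\eta\|_{\mu,r}\lesssim\mu^{-3}$ on $[0,t_m]$. We claim that
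$$
\langle Y-\Xi^L(\phi'),\eta\mathbf 1_{[0,t_m]}\rangle\quad\text{is small.}\tag{3.8}
$$
On each cell, split $\eta$ into its Taylor polynomial of degree $r-1$ and a remainder. The polynomial is resolved, and $\Xi^L(\phi')=\Xi^L(\phi_y)$ on $[0,t_m]$ by causality. So its contribution is small by Step 2. The remainder has $\|\cdot\|_h$-norm $O(\ell^{-r}\mu^{-3})$. Its contribution is small by (3.7) and the bound on $\|Y\|_{L^2}$.

*Step 4: the truncation in $y$ is inactive.* Let $t^*$ be the largest $t\le T$ such that $\|\Phi\|_\mu\le c_*\mu^{-\alpha}$ on $[0,t]$. For a small absolute $c_*$, reflection extends $\Phi|_{[-\mu^2,t^*]}$ to a function $\tilde\Phi\in\frac14B_\mu$. Put
$$
\phi'=\tilde\Phi+I\Phi-\Phi\in\tfrac12B_\mu .
$$
No $y_z$ is truncated up to time $t^*$. Hence $\phi_y=\phi'$ up to time $t^*-C_r\tau$.

Define $\tilde u$ and $e$ by (2.14) with $\phi=\tilde\Phi$. On $[0,t^*]$,
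$$
e=H\star\big(Y-\Xi^L(\phi')\big)+H\star\big(\Xi^L(\phi')-\Xi(\tilde\Phi)\big)-(G-G_\mu-H)\star\Xi(\tilde\Phi).
$$
Each term is small in $\|\cdot\|_\mu$ on this interval. For the first, apply (3.8) to the periodized derivatives of $H(z-\cdot)$, which vanish after time $t^*-\ell\tau$. For the second, use (2.13) and the bound $\|H\star E\|_\mu\lesssim[E]_\mu$, proved like (2.1). The third is $O(\mu^A)$ for every $A$.

Therefore $\mathcal Le$ is small. So is $\tilde u(0)-u_0=P_Nu_0-u_0$. By (2.15), $\tilde u-u_\varepsilon$ is small on $[0,t^*]$. On this interval it follows that
$$
G\star F_\mu(\tilde\Phi)=\tilde u-X-\psi-e=O(\mu^{-1/200}).
$$
We also have there
$$
\Phi=\psi+e+(X-X_\mu)+(G-G_\mu)\star F_\mu(\tilde\Phi).
$$
By (2.1) and (2.10), $\|\Phi\|_\mu\lesssim\mu^{-\alpha+1/200}$ on $[0,t^*]$. For large $N$ this is less than $c_*\mu^{-\alpha}$, so $t^*=T$.

*Step 5: conclusion.* Since $U^m=P_N(\psi+G\star Y)(t_m)$, we have
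$$
P_Nu_\varepsilon(t_m)-U^m=P_N\Big[u_\varepsilon-\tilde u+e+G\star\big(\Xi(\tilde\Phi)-\Xi^L(\phi')\big)+G\star\big(\Xi^L(\phi')-Y\big)\Big](t_m).
$$
Each Fourier coefficient of the last term is small, by (3.8) with
$$
\eta(s,x)=e^{-4\pi^2|k|^2(t_m-s)-2\pi ik\cdot x},\qquad|k|\le N.
$$
The other terms are small by Step 4, (2.13) and (2.1). There are $O(N^d)$ modes, so the error is small in the supremum norm.

For $d=1$ and a grid point $z$,
$$
u_\varepsilon(z)-U(z)=(u_\varepsilon-\tilde u)(z)+G_\mu\star\big(\Xi(\tilde\Phi)-\Xi^L(\phi')\big)(z)+\langle\Xi^L(\phi_y)-Y,G_\mu(z-\cdot)\rangle .
$$
The function $G_\mu(z-\cdot)$ is resolved and bounded in $L^2$. So this error is small as well.

The output does not depend on $\varepsilon$. Letting $\varepsilon\to0$, we find that the errors in (3.5) and (3.6) are small w.o.p. All their moments are bounded by a fixed power of $N$, by Lemma 2.4 and admissibility. By Hölder's inequality, the exceptional event contributes $O(N^{-A})$ for every $A$. It remains to take $L$ with $L/2-c\ge K$. ∎

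**Remark 3.1.** The law of the output is the same for any independent standard normal inputs. So (3.5) and (3.6) also bound the $p$-Wasserstein distance between the simulated and exact discrete trajectories. Up to $O(N^{-K})$, the full error is the projection error. For $d=3$ and $1/2<s\le K+1/2$, Lemma 2.4 and the covariance of $G\star\xi$ give
$$
\max_m\|u(t_m)-U^m\|_{L^p(\Omega;H^{-s})}\lesssim N^{1/2-s}.\tag{3.9}
$$

## 4. The Order Barrier for Linear Functionals

In terms of the number $n$ of inputs, (3.9) has order $(s-1/2)/(5+\delta)$, which is unbounded in $s$. We now show that with linear inputs the order never exceeds $1/5$.

**Theorem 4.1.** *Let $d=3$, $s>1/2$ and $\gamma\in(0,1/5)$. There is $c>0$ such that the following holds for all large $n$. Let $t\in[n^{-\gamma},2n^{-\gamma}]$, let $g_1,\dots,g_n\in L^2([0,T]\times\mathbb T^3)$ be deterministic, and let $\hat u$ be any measurable function of $\langle\xi,g_1\rangle,\dots,\langle\xi,g_n\rangle$. Then*
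$$
\|u(t)-\hat u\|_{L^2(\Omega;H^{-s})}\ge c\,n^{-1/5-(s+1)\gamma}.
$$

Every time grid of step at most $n^{-\gamma}$ contains such a $t$, and $\gamma$ is arbitrarily small. The theorem therefore applies to the error criterion in (3.9).

*Proof. Step 1: expansion.* Take $\mu\asymp t^{1/3}$. Let $\varphi$ be a smooth bump of scale $\mu$, equal to $\mu^{-3}$ for $|x|\le\mu/2$ and supported in $|x|\le\mu$. Put
$$
\eta(z)=\int\varphi(x)\,G_\mu\big((t,x)-z\big)\,dx .
$$
Then $|\eta|\lesssim\mu^{-3}$. Since $\sqrt t\ll\mu$, we have $\eta=\mu^{-3}(1+o(1))$ on $(0,t)\times\{|x|\le\mu/4\}$. Place $2n$ disjoint parabolic cells of scale $h$ in this set, with $h^5\asymp\mu^6/n$.

Apply (2.14) with $\phi=\psi=e^{\cdot\Delta}u_0$. On $[0,t]$, the kernel $G-G_\mu$ and its derivatives are smaller than every power of $\mu$, and w.o.p. so is $\mathcal Le$. Use (2.15) and (2.13), let $\varepsilon\to0$, and treat the exceptional event as before. For large $L$ this gives
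$$
\int u(t)\varphi\,dx=\int\psi(t)\varphi\,dx+\langle\xi,\eta\rangle+\sum_{i\le L}A^i+O_{L^2(\Omega)}(h^2),\tag{4.1}
$$
where $A^i$ is the limit of $A^i_\varepsilon=\langle F^i_\mu(\psi),\eta\rangle$.

*Step 2: a matrix that detects the third chaos.* For a large integer $r$, choose $\chi_0$ smooth and compactly supported in the open unit cell, such that $\chi_*=\partial_{x_1}^r\chi_0$ satisfies $\int\chi_*^3\ne0$. Such a function exists. Otherwise polarization would give $\partial_{x_1}^r(\chi_*^2)=0$, and hence $\chi_*=0$, for every $\chi_0$.

Normalize by $\|\mathcal L\chi_*\|_{L^2}=1$. Let $\chi_j$ be the copy of $\chi_*$ in the $j$-th cell, multiplied by $h^{-1/2}$. The functions $\zeta_j=\mathcal L\chi_j$ are orthonormal. For $A\in L^2(\Omega)$ with third chaos kernel $a$, define the $2n\times2n$ matrix
$$
\mathsf M(A)_{jk}=\langle a,\zeta_j\otimes\zeta_k\otimes\zeta_k\rangle .
$$
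By Bessel's inequality, $\|\mathsf M(A)\|_{\rm HS}\le\|A\|_2$. We may assume that $\hat A=\int\hat u\varphi\,dx$ is square integrable. Its third chaos kernel lies in $\operatorname{span}(g_1,\dots,g_n)^{\otimes3}$, so $\mathsf M(\hat A)$ has rank at most $n$.

The third chaos component of $A^1$ is the limit of $-\langle:\!X_\mu^3\!:,\eta\rangle$. On $[0,t]$ we have $G_\mu\star\zeta_j=\chi_j$, up to an error smaller than every power of $\mu$. So, up to such errors, $\mathsf M(A^1)$ is diagonal, with entries $-\int\eta\chi_j^3$ of modulus $\asymp\mu^{-3}h^{7/2}$. By the Eckart–Young theorem,
$$
\|\mathsf M(A^1)-\mathsf M(\hat A)\|_{\rm HS}\gtrsim\sqrt n\,\mu^{-3}h^{7/2}\asymp h.\tag{4.2}
$$

*Step 3: the higher terms.* Let $2\le i\le L$ and take $\varepsilon\asymp h^{1-\kappa}$. Since $\mu$ is comparable to a fixed positive power of $h$, (2.6) gives, for small $\kappa$,
$$
\|A^i-A^i_\varepsilon\|_2\lesssim h^{1-2\kappa}\mu^{1/2}=o(h).
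$$
The $r$-th spatial derivatives of the third chaos kernel of $A^i_\varepsilon$ have $L^2$-norm $O(\varepsilon^{-r-C})$. The exponent $C$ is independent of $r$, because the derivatives fall on the mollifier. Integrating by parts $r$ times shows that the entries of $\mathsf M(A^i_\varepsilon)$ are $O((h/\varepsilon)^r\varepsilon^{-C})$. For large $r$ it follows that $\|\mathsf M(A^i)\|_{\rm HS}=o(h)$.

Together with (4.1) and (4.2), this gives $\|\int(u(t)-\hat u)\varphi\,dx\|_2\gtrsim h$. The theorem follows from
$$
\|\varphi\|_{H^s}\lesssim\mu^{-s-3/2},\qquad\mu\asymp n^{-\gamma/3},\qquad h\asymp n^{-(1+2\gamma)/5}.\qquad∎
$$
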